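\documentclass[12pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,dsfont,paralist,natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathds{R}}
\newcommand{\E}{\mathds{E}}
\newcommand{\ind}{\mathds{1}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Qd}{\mathcal{Q}^{\mathrm{det}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\term}[1]{\textit{\textbf{#1}}}

\begin{document}
\title{\textbf{Deterministic Monotonicity and Mechanism Equivalence}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
With independent atomless values and at least five bidders, every Bayesian incentive compatible auction of one object has exactly the same interim allocations and payments as an auction that is both deterministic and dominant-strategy incentive compatible. With two, three, or four bidders, this fails even approximately. Border's inequalities therefore characterize the reduced forms of deterministic dominant-strategy auctions precisely when there are five or more bidders. The equivalence extends to every linear environment in which sufficiently many rivals compete for a bounded number of prizes, including multi-unit, position, double, and matroid auctions.
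\end{abstract}
\newpage

\section{Introduction}

A designer who has found a good Bayesian incentive compatible (BIC) mechanism often wants two more things from it. It should be dominant-strategy incentive compatible (DIC), so that beliefs do not matter. It should also be deterministic, so that nobody has to trust the designer's lottery. With independent atomless values and linear utilities, either property is free. \citet{mv} and \citet{ggkms} show that the interim payoffs of any BIC mechanism can be replicated by a randomized DIC mechanism. \citet{chls} show that they can be replicated by a deterministic BIC mechanism.

Can the designer have both? The known results point toward a negative answer. From their characterization of extreme monotone marginals, \citet{yy} derive an anti-equivalence theorem: with two agents and two alternatives, a deterministic DIC mechanism replicates no allocation rule except its own. \citet{liu} find that deterministic DIC auctions with two or three bidders obey restrictions strictly stronger than the feasibility conditions of \citet{border}.

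In this paper, we show that competition removes the conflict, and that a small amount of competition is enough. With five or more bidders, \emph{every} BIC auction of one object is exactly equivalent to a deterministic DIC auction. No symmetry or regularity is required. The number five cannot be lowered, even if approximate equivalence is all that is asked.

\paragraph{Abstract Results.} Let the types of $n$ agents be independent and uniform on $(0,1)$. An allocation rule is \term{monotone} if each agent's allocation is nondecreasing in her own type at every profile of the others' types. Its \term{reduced form} lists each agent's expected allocation given her own type. We compare the set $\cQ$ of all nondecreasing reduced forms with the set $\Qd$ of reduced forms of deterministic monotone rules.

For a single object, our main result (Theorem~\ref{thm:five}) is that $\Qd=\cQ$ whenever $n\ge5$. Our second result (Theorem~\ref{thm:four}) is that $\Qd$ is not even dense in $\cQ$ when $2\le n\le4$. Our third result (Theorem~\ref{thm:rivals}) allows an arbitrary finite set of alternatives. It shows that $\Qd=\cQ$ as soon as on the order of $k^2\log k$ of the agents are rivals for $k$ prizes, however the alternatives affect everyone else.

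The natural way to replace a lottery is to read random numbers from the types of agents who lose. The difficulty is that every type of every agent may have to win with positive probability, and an agent who can win must not be able to turn the draw in her favor. Our main tool is a \term{level representation} (Proposition~\ref{prop:level}). For any partition of the agents into groups, every reduced form arises from a lottery in which each group is ranked internally by fixed levels. Chance only merges the groups' rankings and breaks ties. A large enough group then either contains an agent who is sure to lose, or contains many agents who are tied and can supply randomness to one another.

\paragraph{Economic Applications.} Our first application is a joint equivalence theorem for auctions, which delivers the conclusions of \citet{mv} and \citet{chls} in a single mechanism. In that mechanism, each bidder faces a take-it-or-leave-it price determined by the other bids.

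Our second application is Border's theorem for deterministic DIC auctions. With five or more bidders, determinism and dominant strategies together add no constraint to a design problem posed in interim terms. This includes problems with concave objectives or fairness constraints, whose solutions need not be extreme points.

Our last application extends the equivalence to multi-unit auctions, position auctions, double auctions, and matroid environments, when the number of agents is large relative to the number who can be served.

\subsection{Related Literature}

The equivalence of BIC and randomized DIC mechanisms has been obtained through extreme points (\citealt{mv}; \citealt{kms}), convex minimization (\citealt{ggkms}), and support functions (\citealt{gk}); \citet{whitmeyer} identifies the finite preference domains on which it holds universally. \citet{aks} characterize the extreme asymmetric reduced-form auctions and show that every reduced form comes from a \emph{mixture} of deterministic DIC auctions. Proposition~\ref{prop:level} selects a mixture with additional structure. Its proof uses the ironing of \citet{myerson}, as in \citet{gk}. Our theorems then remove the mixture.

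The closest papers impose determinism and dominant strategies together. \citet{chls} give an example in which joint equivalence fails, and \citet{yy} show that it holds only trivially with two agents and two alternatives. \citet{arigapudi} studies the question when the auction must also be symmetric, a requirement we do not impose. \citet{liu} characterize the strictly increasing deterministic DIC reduced forms for two bidders, and the constant ones for three bidders. Failure of exact equivalence for two and three bidders is therefore known. To our knowledge, the positive results and the four-bidder obstruction are new.

Letting some agents decide among the others is a central idea in impartial selection (\citealt{alon}; \citealt{hm}; \citealt{np}), from which we borrow the word ``jury.'' \citet{aggarwal} use the other bids to derandomize digital-goods auctions while approximately preserving revenue, and \citet{walsh} replaces the designer's coins by the agents' mixed strategies. We keep pure dominant strategies and preserve the entire reduced form. The jury selection used for Theorem~\ref{thm:rivals} adapts a construction of \citet{bsw}.

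Section~\ref{sec:rules} develops the level representation. Section~\ref{sec:det} states the main theorems, Section~\ref{sec:app} applies them, and Section~\ref{sec:conc} concludes. Proofs not given in the text are in Appendix~\ref{app}.

\section{Monotone Allocation Rules}\label{sec:rules}

Let $N=\{1,\dots,n\}$ with $n\ge2$. Type profiles $s$ are uniform on $(0,1)^n$. We write $|\cdot|$ for Lebesgue measure, $\#$ for cardinality, and $e_i$ for the $i$th unit vector. Fix a nonempty finite set $X\subset\R^n$ of alternatives.

An \term{allocation rule} is a Borel map $x:(0,1)^n\to\mathrm{co}(X)$. It is \term{deterministic} if it takes values in $X$. It is \term{monotone} if $x_i(\cdot,s_{-i})$ is nondecreasing for every $i$ and every $s_{-i}$. Its \term{reduced form} is the tuple $q$ given by
\[
q_i(s_i)=\int x_i(s_i,s_{-i})\dd s_{-i}\,.
\]
Let $\cQ$ be the set of reduced forms of allocation rules for which every $q_i$ is nondecreasing. Let $\Qd\subseteq\cQ$ be the set of reduced forms of deterministic monotone rules. Reduced forms are identified up to null sets and carry the $L^1$ norm.

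A \term{priority order} $\succ$ assigns to each $s$ a strict linear order of the agents. The comparison of $i$ and $j$ depends only on $(s_i,s_j)$, and $i\succ j$ persists when $s_i$ increases. Given a partition of $N$ into groups, $G(i)$ denotes the group of agent $i$.

\begin{prop}[Level representation]\label{prop:level}
Fix $q\in\cQ$ and a partition of $N$. There exist nondecreasing right-continuous functions $\ell_i:(0,1)\to[0,1]$, a standard Borel probability space $(\Omega,P)$, and jointly Borel families of deterministic monotone rules $x^\omega$, priority orders $\succ_\omega$, and nondecreasing functions $\phi^\omega_G:[0,1]\to[0,1]$, such that $\int x^\omega P(\mathrm{d}\omega)$ has reduced form $q$ and the following hold for all $\omega$ and all $i\ne j$.
\begin{compactenum}[(i)]
\item If $x^\omega(s)+\lambda(e_j-e_i)\in X$ for some $\lambda>0$, then $i\succ_\omega j$ at $s$.
\item We have $i\succ_\omega j$ at $s$ if $G(i)=G(j)$ and $\ell_i(s_i)>\ell_j(s_j)$, and also if
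\[
\phi^\omega_{G(i)}(\ell_i(s_i))>\phi^\omega_{G(j)}(\ell_j(s_j))\,.
\]
\item If $G(i)\ne G(j)$, the two sides of this inequality differ for almost every $s$.
\item If $G(i)=G(j)$ and $\ell_i^{-1}(t)$ has positive length, then $\ell_j^{-1}(t)$ is empty or has positive length.
\end{compactenum}
\end{prop}

We call $\ell_i(s_i)$ the \term{level} of agent $i$, and $\phi_G^\omega(t)$ the \term{score} of level $t$ in group $G$. A level $t$ is an \term{atom} of $G$ if $\ell_i^{-1}(t)$ has positive length for some $i\in G$. The levels do not depend on $\omega$. Chance can reverse two members of a group only if they have the same level, and then, almost surely, no outsider is ranked between them.

The proof adds a small independent shock to each group's weight in a penalized optimization problem. The shocks eliminate ties across groups and leave comparisons within groups untouched. The levels are limits of the ironed multipliers, suitably normalized.

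\section{Deterministic Reduced Forms}\label{sec:det}

\subsection{A Single Object}

Let $X^{=}=\{e_1,\dots,e_n\}$ and $X^{\le}=X^{=}\cup\{0\}$. These describe one object that must be allocated or may be withheld, respectively.

\begin{theorem}\label{thm:five}
Let $X$ be $X^=$ or $X^\le$. If $n\ge5$, then $\Qd=\cQ$.
\end{theorem}

\begin{ex}[A fair lottery without a lottery]\label{ex}
Let $n=5$ and $q_i\equiv1/5$. Agent 1 wins if $s_2<2/5$ and $s_5<1/2$. Agent 2 wins if $s_1<2/5$ and $s_5\ge1/2$. Agent 5 wins if $s_1,s_2>1-1/\sqrt5$. These events are disjoint, and each has probability $1/5$. The remaining event depends only on $(s_1,s_2,s_5)$. Use these three types to divide it equally between agents 3 and 4. Nobody can affect whether she wins. \qed
\end{ex}

The level representation reduces the general case to a construction of this kind. Form the groups $\{1,2\}$, $\{3,4\}$, and $\{5,\dots,n\}$. The type space splits into blocks that a winner cannot leave by raising her type, so the blocks can be treated separately. The difficult blocks are those in which both pairs can be tied.

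In such a block, the third group decides which member of one pair is eligible, as $s_5$ does in Example~\ref{ex}. This wastes half of the probability that the third group does not need. We assign this role to the pair that is less likely to win, which can afford the loss. The other pair collects everything that remains. Its members' types matter to the others only through its highest level, so its own tie can be broken by the types of the others.

\begin{theorem}\label{thm:four}
Let $X$ be $X^=$ or $X^\le$. If $2\le n\le4$, then $\Qd$ is not dense in $\cQ$. Specifically, draw a cap $\kappa$ uniformly from $(0,1/20)$ and give the object to an agent with the highest $\min\{s_i,\kappa\}$, breaking ties uniformly. The resulting reduced form is not in the closure of $\Qd$.
\end{theorem}

Under this reduced form, high types cannot affect their own allocation, yet the threshold at which an agent starts to win has no atoms. With four agents, these facts force every profile of high types to lie on a coordinate plane with a constant winner. We show that such planes cannot cover the four-dimensional cube while giving every agent a share.

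\subsection{General Sets of Alternatives}

Let $k\ge1$. A set $U\subseteq N$ is a set of \term{$k$-rivals} if $x_i\ge0$ for all $x\in X$ and $i\in U$, and the following exchange property holds. Whenever $x\in X$, $i\in U$, $x_i>0$, and $J\subseteq U\setminus\{i\}$ has $k$ elements,
\[
x+\lambda(e_j-e_i)\in X\quad\text{for some }j\in J\text{ and }\lambda>0\,.
\]
Thus, among any $k$ rivals of an agent who is served, one could take over some of her allocation. Nothing is assumed about agents outside $U$.

\begin{theorem}\label{thm:rivals}
There is a number $n_0(k)=O(k^2\log(k+1))$ such that $\Qd=\cQ$ whenever there is a set of at least $n_0(k)$ $k$-rivals.
\end{theorem}

The proof takes two large groups of rivals. An agent with more than $k$ higher levels in her group is never served, so her type can be used to draw $\omega$. If there is no such agent, each group has a large tie at the bottom. One of the two ties outranks the other with probability at most $1/2$. The agents in that tie select a small jury from among themselves, which simulates the draws in which their tie prevails. The profiles left over are used for the other draws, in which everyone in the tie loses.

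\begin{rmk}
A large population is not enough without rivalry. For a public good, $X=\{0,(1,\dots,1)\}$, the reduced form $q_i\equiv1/2$ is outside $\Qd$ for every $n$. A monotone rule with this reduced form is almost everywhere independent of each coordinate, and hence almost everywhere constant.
\end{rmk}

\section{Economic Applications}\label{sec:app}

Agent $i$ has utility $\theta_ix_i-t_i$, where $t_i$ is her payment. Values are independent, and $\theta_i$ has a continuous, strictly increasing distribution function $F_i$ on a bounded open interval $(\underline\theta_i,\overline\theta_i)$. We identify $\theta_i$ with its quantile $s_i=F_i(\theta_i)$. By \citet{myerson}, an allocation rule is part of a BIC mechanism if and only if its reduced form is nondecreasing. Likewise, it is part of a DIC mechanism if and only if it is monotone.

\subsection{Mechanism Equivalence}

Following \citet{ggkms}, call two mechanisms \term{payoff-equivalent} if every type's interim utility and the expected surplus are the same in both.

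\begin{prop}\label{prop:equiv}
Every BIC mechanism is payoff-equivalent to a deterministic DIC mechanism if and only if $\Qd=\cQ$. For a single object, this holds if and only if $n\ge5$.
\end{prop}

\begin{proof}
Interim utility in a BIC mechanism is $U_i(\theta_i)=\underline U_i+\int_{\underline\theta_i}^{\theta_i}q_i(v)\dd v$ for a constant $\underline U_i$. Payoff-equivalent mechanisms therefore have the same reduced form. Conversely, let $x$ be a deterministic monotone rule with reduced form $q$, and set
\[
t_i(\theta)=\theta_ix_i(\theta)-\int_{\underline\theta_i}^{\theta_i}x_i(v,\theta_{-i})\dd v-\underline U_i\,.
\]
This mechanism is DIC, has interim utilities $U_i$, and has expected surplus $\sum_i\E[\theta_iq_i(\theta_i)]$. The last claim follows from Theorems~\ref{thm:five} and~\ref{thm:four}.
\end{proof}

Interim payments are preserved almost everywhere, and so is expected revenue. If the original auction is interim individually rational, the new one is ex-post individually rational. If $\underline U_i=0$ for all $i$, losers pay nothing and the winner pays a price set by the other bids. The new auction depends on the prior and need not be anonymous. Ex-post constraints on payments, such as ex-post budget balance, need not be preserved.

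\subsection{Deterministic Reduced Form Auctions}

\begin{prop}\label{prop:border}
Let $n\ge5$. Nondecreasing functions $q_i:(0,1)\to[0,1]$ are the reduced form of a deterministic DIC auction if and only if
\begin{equation}\label{eq:border}
\sum_{i=1}^n\int_{u_i}^1q_i(s_i)\dd s_i\le1-\prod_{i=1}^nu_i\qquad\text{for all }u\in[0,1]^n\,.
\end{equation}
\end{prop}

\begin{proof}
By the asymmetric form of Border's theorem (\citealt{mierendorff}; \citealt{ckm}), \eqref{eq:border} characterizes $\cQ$ for $X^\le$. Apply Theorem~\ref{thm:five}.
\end{proof}

Extreme-point arguments yield a deterministic DIC optimum for a convex objective over $\cQ$. Proposition~\ref{prop:border} yields one for every interim design problem that has a solution. For example, the designer may be averse to inequality in interim utilities, or may require identical bidders to receive identical interim treatment. The rationing that such problems call for can be carried out without randomization and in dominant strategies.

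\subsection{Multi-Unit, Position, Double, and Matroid Auctions}

\begin{prop}\label{prop:multi}
Every BIC mechanism is payoff-equivalent to a deterministic DIC mechanism in each of the following cases.
\begin{compactenum}[(i)]
\item $X\subset\R_+^n$ is invariant under permutations of the agents, each alternative has at most $k$ positive entries, and $n\ge n_0(k)$.
\item $X$ consists of the indicator vectors of the independent sets, or of the bases, of a matroid of rank at most $k$, and $n$ exceeds a bound depending only on $k$.
\end{compactenum}
\end{prop}

\begin{proof}
By Theorem~\ref{thm:rivals} and Proposition~\ref{prop:equiv}, it suffices to find $n_0(k)$ $k$-rivals. In (i), if $x_i>0$, any $k$ other agents include some $j$ with $x_j=0$. Exchanging $i$ and $j$ shows that $N$ is a set of $k$-rivals.

In (ii), Ramsey's theorem gives a set $U$ of $n_0(k)$ agents within which independence depends only on cardinality. Any $k$ members of $U$ then span $U$. Let $I$ be feasible, $i\in I\cap U$, and $J\subseteq U\setminus\{i\}$ with $\#J=k$. Since $J$ spans $i$ and $I\setminus\{i\}$ does not, some $j\in J$ lies outside the span of $I\setminus\{i\}$. Thus $(I\setminus\{i\})\cup\{j\}$ is feasible.
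\end{proof}

Case (i) covers the sale of $k$ identical units, or of $k$ positions of different qualities, to unit-demand bidders. It also covers double auctions with $k$ single-unit sellers and unit-demand buyers, where $x_i$ records whether trader $i$ ends up holding a unit.

\section{Conclusion}\label{sec:conc}

Determinism and dominant strategies can be imposed together, without changing any interim payoff, on every single-object auction if and only if there are at least five bidders. The same conclusion holds in general linear environments with enough rivals. We do not know the best bound in Theorem~\ref{thm:rivals}. In particular, it remains open whether a number of bidders independent of $k$ suffices for $k$ identical units.

\appendix
\section{Omitted Proofs}\label{app}

\subsection{Proof of Proposition~\ref{prop:level}}

We first introduce two compact spaces.

Let $\Delta$ be the set of nonzero vectors of the form $x-x'$, with $x,x'\in X$, or $e_i-e_j$. A \term{pattern} is a vector $(\ind\{v\cdot d>0\})_{d\in\Delta}$, where $v\in\R^n$ satisfies $v\cdot d\ne0$ for all $d\in\Delta$. A \term{ranking} is a map $\chi$ from $(0,1)^n$ to patterns such that $\chi_d$ is nondecreasing in $s_i$ when $d_i\ge0$ and nonincreasing in $s_i$ when $d_i\le0$.

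A ranking determines a priority order, with $i\succ j$ if and only if $\chi_{e_i-e_j}=1$. It also determines a best alternative $x^\chi(s)$, the maximizer of $v\cdot x$ over $X$ for any $v$ with pattern $\chi(s)$. Together these satisfy (i). The rule $x^\chi$ is monotone: if $x$ beats $x'$ at $s$ and $x_i\ge x_i'$, it still does when $s_i$ increases. Let $q^\chi$ be its reduced form.

\begin{lemma}\label{lem:rank}
The set $\mathcal R$ of rankings, modulo null sets, is compact in $L^1$. Representatives can be chosen that are rankings, are jointly Borel in $(\chi,s)$, and satisfy $\chi_d(s)=1$ whenever $\chi_d=1$ almost everywhere on some box $\prod_i[s_i,s_i+h]$ with $h>0$.
\end{lemma}

\begin{proof}
By Helly's theorem for multivariate monotone functions, any sequence of rankings has an almost everywhere convergent subsequence. The coordinatewise upper limit $\chi$ of this subsequence has the required monotonicity and is a pattern almost everywhere.

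For any such $\chi$, take right limits successively in $s_n,\dots,s_1$ to obtain $\chi^+$. Each step preserves monotonicity and changes only a null set. By bounded convergence, every real function $F$ on $\{0,1\}^\Delta$ satisfies
\[
F(\chi^+(s))=\lim_{h_1\downarrow0}\cdots\lim_{h_n\downarrow0}\frac1{h_1\cdots h_n}\int_{\prod_i[s_i,s_i+h_i]}F(\chi(t))\dd t\,.
\]
Hence $\chi^+$ is a pattern everywhere, depends only on the class of $\chi$, and has the stated properties.
\end{proof}

Next let $z=(z_i)_{i\in G}$ be bounded nondecreasing functions on $(0,1)$. The associated \term{pooled variable} is $Z=z_I(T)$, with $(I,T)$ uniform on $G\times(0,1)$. Define the \term{normalization} of $z$ by
\[
\nu_G(z)_i(t)=\Pr(Z<z_i(t))\,.
\]
Almost every value $y$ of $Z$ satisfies
\begin{equation}\label{eq:right}
\Pr(y\le Z<y+\delta)>0\qquad\text{for all }\delta>0\,.
\end{equation}
Normalization therefore leaves each indicator $\ind\{z_i(t)<z_j(t')\}$ unchanged almost everywhere. In particular, it is idempotent. Let $\mathcal W=\{w:\nu_N(w)=w\}$, modulo null sets.

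\begin{lemma}\label{lem:norm}
The set $\mathcal W$ is compact in $L^1$. For all $i,j\in N$, the map $w\mapsto\ind\{w_i(t)<w_j(t')\}$ from $\mathcal W$ to $L^1((0,1)^2)$ is continuous. In particular, each $\nu_G$ is continuous on $\mathcal W$.
\end{lemma}

\begin{proof}
By Helly's theorem, it suffices to consider $w^m\in\mathcal W$ converging almost everywhere to some $w$. Let $W_m$ and $W$ be the pooled variables, with primes denoting an independent copy. Normalization implies $\Pr(W_m\le t)\ge t$ on $[0,1]$. The same then holds for $W$, so $\Pr(W<t)\ge t$. Thus
\[
\Pr(W'<W)\ge\E[W]=\lim_m\E[W_m]=\lim_m\Pr(W_m'<W_m)\,.
\]
Also, $\ind\{W'<W\}\le\liminf_m\ind\{W_m'<W_m\}$ almost surely. Together these facts give $L^1$ convergence of the indicators. Integrating in one variable gives $w^m=\nu_N(w^m)\to\nu_N(w)$, so $w\in\mathcal W$.
\end{proof}

\paragraph{Step 1: A penalized problem.} Let $\Xi$ be the unit cube with one coordinate for each group. Identify $\xi\in\Xi$ with the tuple of constant functions $(\xi_{G(i)})_{i\in N}$. Write $\langle z,q\rangle=\sum_i\int z_iq_i$, and let $\|\cdot\|$ be the associated norm. Fix $\eps>0$. Among probability measures $\mu$ on $\Xi\times\mathcal R$ with uniform first marginal, maximize
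\[
\eps\int\langle\xi,q^\chi\rangle\dd\mu-\frac12\|q-q^\mu\|^2\,,\qquad\text{where }q^\mu=\int q^\chi\dd\mu\,.
\]
A maximizer $\mu$ exists by compactness. Put $z=q-q^\mu$. By the first-order condition, $\mu$ also maximizes $\mu'\mapsto\int\langle z+\eps\xi,q^\chi\rangle\dd\mu'$ over the same set.

Let $\bar z_i$ be the right derivative of the convex envelope of $t\mapsto\int_0^tz_i$. The ironing inequality of \citet{myerson} says that $\int z_ig\le\int\bar z_ig$ for every bounded nondecreasing $g$, with equality if $g$ is a function of $\bar z_i$. Put $y^\xi=\bar z+\eps\xi$, and write $y^\xi(s)=(y_i^\xi(s_i))_i$. For every $q'\in\cQ$,
\begin{equation}\label{eq:iron}
\langle z+\eps\xi,q'\rangle\le\langle y^\xi,q'\rangle\le\int\max_{x\in X}y^\xi(s)\cdot x\dd s\,.
\end{equation}

For a ranking $\chi$, define $\chi^\xi_d(s)$ to be $1$, $0$, or $\chi_d(s)$ according as $y^\xi(s)\cdot d$ is positive, negative, or zero. This is again a ranking. Monotonicity is inherited, and if $v$ has pattern $\chi(s)$, then $y^\xi(s)+\delta v$ has pattern $\chi^\xi(s)$ for small $\delta>0$. If $\chi$ is constant, $q^{\chi^\xi}$ attains equality throughout \eqref{eq:iron}.

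Optimality of $\mu$ now implies that $q'=q^\chi$ attains equality throughout \eqref{eq:iron} for $\mu$-almost every $(\xi,\chi)$. This has two consequences. First, $x^\chi(s)$ maximizes $y^\xi(s)\cdot x$ for almost every $s$, so $q^{\chi^\xi}=q^\chi$. Second, $\langle z+\eps\xi,q-q^\chi\rangle\le0$. Integrating the latter inequality gives
\[
\|q-q^\mu\|^2\le\eps\int\langle\xi,q^\chi-q\rangle\dd\mu=O(\eps)\,.
\]

\paragraph{Step 2: The limit.} Let $P_\eps$ be the law of $(\chi^\xi,\nu_N(y^\xi))$ under $\mu$. Then $\int q^\chi\dd P_\eps=q^\mu$. Moreover, $P_\eps$-almost every $(\chi,w)\in\mathcal R\times\mathcal W$ satisfies:
\begin{compactenum}[(a)]
\item $w_i(s_i)>w_j(s_j)$ implies $\chi_{e_i-e_j}(s)=1$, for almost every $s$;
\item $w_i(s_i)\ne w_j(s_j)$ for almost every $s$, whenever $G(i)\ne G(j)$;
\item $\nu_G(w)=\nu_G(\bar z)$ for each group $G$.
\end{compactenum}
Here (b) holds because $\xi$ has a density, and (c) holds because $\xi$ is constant within groups.

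Let $P$ be a weak limit point of $P_\eps$ as $\eps\to0$. Then $\int q^\chi\dd P=q$. By Lemma~\ref{lem:norm}, (a) and (b) are closed conditions, so they hold $P$-almost surely. The law of $\nu_G(w)$ under $P$ is a limit of point masses. Hence $\nu_G(w)$ almost surely equals a fixed tuple $(\ell_i)_{i\in G}$, which we take to be right-continuous.

Let $\Omega$ be the closed set of pairs $\omega=(\chi,w)$ with these properties. Let $x^\omega$ and $\succ_\omega$ be given by the representative of $\chi$ from Lemma~\ref{lem:rank}. With $W_G$ the pooled variable of $(w_i)_{i\in G}$, set
\[
\phi_G^\omega(t)=\sup\{y\in[0,1]:\Pr(W_G<y)\le t\}\,.
\]
This function is jointly Borel, and it is nondecreasing and right-continuous in $t$. By \eqref{eq:right}, $w_i=\phi_{G(i)}^\omega\circ\ell_i$ almost everywhere. Thus (b) gives (iii), and (a) gives (ii) for almost every $s$. Each strict inequality in (ii) persists on a box $\prod_i[s_i,s_i+h]$ by right-continuity. Lemma~\ref{lem:rank} therefore gives (ii) for every $s$.

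Finally, let $t$ be an atom of $G$, with pooled probability $\delta>0$. Since $(\ell_i)_{i\in G}$ is normalized, almost no type in $G$ has a level in $(t,t+\delta)$. If $\ell_j(s_j)=t$, right-continuity then forces $\ell_j=t$ on a right neighborhood of $s_j$. This proves (iv). \qed

\subsection{Proof of Theorem~\ref{thm:five}}

Here and in the proof of Theorem~\ref{thm:rivals}, we use the following standard fact. If $Z$ is a Borel subset of a Euclidean cube, every measure of mass $|Z|$ on a nonempty standard Borel space is the image of Lebesgue measure under a Borel map on $Z$. We also need a way to shrink nested sets.

\begin{lemma}[Thinning]\label{lem:thin}
For every nested family $\mathcal C$ of Borel subsets of $Z$, there is a Borel function $u:Z\to[0,\infty]$ such that $|W\cap\{u<r\}|=r$ for all $W\in\mathcal C$ and $0\le r\le|W|$.
\end{lemma}

\begin{proof}
Extend $\mathcal C$ to a maximal chain of Borel sets modulo null sets. Since the measure is atomless, this chain contains exactly one set $Z_r$ of each measure $r\in[0,|Z|]$. Choose representatives for rational $r$, and let $u(z)$ be the infimum of the rational $r$ with $z\in Z_r$. Then $\{u<r\}=Z_r$ up to a null set.
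\end{proof}

Apply Proposition~\ref{prop:level} to the groups $A=\{1,2\}$, $B=\{3,4\}$, and $C=\{5,\dots,n\}$. Put $S_C=(0,1)^C$. The \emph{level of a group} is the highest level of its members. Denote these levels by $a$, $b$, and $c$, suppressing their dependence on $s$.

Say that a group \emph{leads} under $\omega$ if its level has a strictly higher score than the other two. Let $p_G(a,b,c)$ be the probability that $G$ leads. It is nondecreasing in the level of $G$ and nonincreasing in the other two levels, and $p_A+p_B+p_C\le1$. Define
\[
y_i(s)=P\big(G(i)\text{ leads and }i\text{ is first in }G(i)\text{ under }\succ_\omega\big)\,.
\]
Then $\sum_{i\in G}y_i=p_G$. The function $y_i$ is nondecreasing in $s_i$, and it vanishes unless $i$ has the highest level in her group. It depends on the other groups only through their levels, in which it is nonincreasing.

By (i), $x^\omega$ gives the object only to the agent who is first overall. By (ii) and (iii), the reduced form $\bar q$ of $y$ therefore satisfies $\bar q\ge q$, with equality if $X=X^=$. It suffices to construct a monotone rule with values in $X^=$ and reduced form $\bar q$. Indeed, under such a rule, the sets of $s_{-i}$ at which the various types $s_i$ win are nested. If $X=X^\le$, intersect them with $\{u_i<q_i(s_i)\}$, where $u_i$ comes from Lemma~\ref{lem:thin}. This preserves monotonicity and yields $q$.

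\paragraph{Step 1: Blocks.} For each $\alpha$ such that both $\ell_1^{-1}(\alpha)$ and $\ell_2^{-1}(\alpha)$ have positive length, define the \emph{tie cell}
\[
K_\alpha=\{s_A:\min\{\ell_1(s_1),\ell_2(s_2)\}=\alpha\}\,.
\]
Let $K_*$ be the complement of these countably many cells. Define cells $L_\beta$ and $L_*$ for $B$ in the same way. An agent with the weakly higher level in her pair does not change its cell by raising her type. Within $A$ and $B$, we only award the object to such agents.

It therefore suffices to treat each block $K\times L\times S_C$ separately, where $K$ and $L$ are cells. On each block we construct a monotone rule that contributes the same amount to the reduced form as $y$ does. Exchanging the roles of $A$ and $B$ if necessary, we are in one of two cases.
\begin{compactitem}
\item $K=K_*$. In this case put $\beta=0$.
\item $K=K_\alpha$, $L=L_\beta$, and $\kappa:=\int p_A(\alpha,\beta,c)\dd s_C\le\int p_B(\alpha,\beta,c)\dd s_C$. In this case put $I_i=\ell_i^{-1}(\alpha)$ for $i\in A$.
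\end{compactitem}
In both cases $b\ge\beta$ on $L$. For $\{i,j\}=A$, define the targets
\[
m_i(s_i,b)=\int\ind_K(s_A)\,y_i(s_A,b,c)\dd s_j\dd s_C\,,\qquad m_C(c,b)=\int_Kp_C(a,b,c)\dd s_A\,.
\]
Each is nondecreasing in its first argument and nonincreasing in $b$.

\paragraph{Step 2: Meeting the targets of $A$ and $C$ at $b=\beta$.} Let $f(a,c)=1-p_C(a,\beta,c)$, which is nondecreasing in $a$ and nonincreasing in $c$. For $\{i,j\}=A$, let
\[
T_i(s_i)=\{s_j:s_A\in K,\ \ell_j(s_j)\le\ell_i(s_i)\}\,.
\]
If $K=K_*$, make the inequality strict; by (iv), this removes only a null set. The sets $T_i(s_i)$ increase with $s_i$. In a tie cell, $T_i(s_i)=I_j$ if $\ell_i(s_i)\ge\alpha$, and it is empty otherwise.

Set $g_i(s_i)=|T_i(s_i)|$, with one exception. For $s_i\in I_i$ in a tie cell, set $g_i(s_i)=m_i(s_i,\beta)/\kappa$, or $g_i(s_i)=|I_j|/2$ if $\kappa=0$. In that case, $y_1+y_2=p_A$ gives $g_i\le|I_j|$ and $\int_{I_1}g_1+\int_{I_2}g_2=|I_1||I_2|$. In both cases, therefore, $g_i$ is nondecreasing, $g_i\le|T_i|$, and for every $c$,
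\begin{equation}\label{eq:area}
\sum_{i\in A}\int f(\ell_i(s_i),c)\,g_i(s_i)\dd s_i=\int_Kf(a,c)\dd s_A\,.
\end{equation}

Let $u_i$ be given by Lemma~\ref{lem:thin} for the family $\{T_i(s_i)\}$. Define
\begin{align*}
R_i(c)&=\{s_A:s_j\in T_i(s_i),\ u_i(s_j)<f(\ell_i(s_i),c)\,g_i(s_i)\}\,,\\
V(c)&=K\setminus(R_1(c)\cup R_2(c))\,.
\end{align*}
The set $R_i(c)$ is upward closed in $s_i$ and decreases with $c$. So $V(c)$ increases with $c$, and by \eqref{eq:area},
\[
|V(c)|\ge|K|-\int_Kf(a,c)\dd s_A=m_C(c,\beta)\,.
\]

Let $W_i=\{(s_A,s_C):s_A\in R_i(c)\}$. If $K=K_*$, the sets $W_1$ and $W_2$ are disjoint. In a tie cell they can overlap only over $I_1\times I_2$, and we separate them as follows. Our choice of roles gives $2\kappa\le\int f(\alpha,c)\dd s_C$. So $S_C$ has a Borel partition into $E_1$ and $E_2$ with
\[
\int_{E_i}f(\alpha,c)\dd s_C\ge\kappa\qquad\text{for }i=1,2\,.
\]
Delete $I_1\times I_2\times E_j$ from $W_i$. The two sets are now disjoint, and $W_i$ is still upward closed in $s_i$.

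The section $W_i(s_i)$ has measure at least $m_i(s_i,\beta)$. For $s_i\in I_i$ in a tie cell, its measure is at least $\kappa g_i(s_i)=m_i(s_i,\beta)$. In all other cases its measure is
\[
|T_i(s_i)|\int f(\ell_i(s_i),c)\dd s_C\ge|T_i(s_i)|\int p_A(\ell_i(s_i),\beta,c)\dd s_C\ge m_i(s_i,\beta)\,.
\]

\paragraph{Step 3: Giving the remainder to $B$.} Apply Lemma~\ref{lem:thin} to the families $\{W_i(s_i)\}$ and $\{V(c)\}$, obtaining functions $v_i$ and $v_C$. Award the object
\begin{compactitem}
\item to agent $i\in A$ if $(s_A,s_C)\in W_i$ and $v_i(s_j,s_C)<m_i(s_i,b)$;
\item to group $C$ if $s_A\in V(c)$ and $v_C(s_A)<m_C(c,b)$;
\item to group $B$ otherwise.
\end{compactitem}
These events are disjoint, and the allocations of agents 1 and 2 are monotone. Since $b\ge\beta$, Step 2 shows that the targets $m_i(s_i,b)$ and $m_C(c,b)$ are met exactly.

Let $Z_B=K\times S_C$ and $Z_C=K\times L$. For $G\in\{B,C\}$, the set $Y_G(t)\subseteq Z_G$ of outside types at which $G$ receives the object depends only on the level $t$ of $G$. It increases with $t$. For $G=B$, this is because all three targets are nonincreasing in $b$. Moreover,
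\begin{equation}\label{eq:group}
|Y_G(t)|=\int_{Z_G}p_G\dd s_{-G}\,.
\end{equation}
For $G=C$ this holds by construction. For $G=B$ the left side equals $\int_{Z_B}(1-p_A-p_C)$. By (iii), \eqref{eq:group} then holds for almost every $s_B\in L$, and whenever $t\ge\beta$ is an atom of $B$.

\paragraph{Step 4: Allocating within $B$ and $C$.} Let $G\in\{B,C\}$ receive the object at level $t$. Give it to the first member of $G$ under $\succ_\omega$, with $\omega$ chosen as follows. If $t$ is not an atom of $G$, use a fixed $\omega_0$. If it is, let $\omega=\omega_t(s_{-G})$, where the Borel map $\omega_t:Y_G(t)\to\Omega$ carries Lebesgue measure to
\[
\big|\{s_{-G}\in Z_G:G\text{ leads at level }t\text{ under }\omega\}\big|\,P(\mathrm d\omega)\,.
\]
Such a map exists by \eqref{eq:group}.

Let $x$ be the resulting rule. For $i\in G$, we have $\int_{Z_G}x_i=\int_{Z_G}y_i$ whenever the level of $G$ is an atom. At almost every other $s_G$, one member has a strictly higher level than the rest, and the same equality follows from (ii) and \eqref{eq:group}.

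Finally, let a winner $i\in G$ raise her type. If her level does not change, neither does $Y_G(t)$ or $\omega$, and she remains first. If her level rises, $Y_G(t)$ grows, and she becomes the only member of $G$ at the highest level. She is then first under every $\omega$. In either case she still wins, so $x$ is monotone. There are countably many blocks and atoms, so $x$ is Borel. \qed

\subsection{Proof of Theorem~\ref{thm:four}}

Put $\eps=1/20$, and let $q$ be the reduced form in the statement. Each $q_i$ is continuous and nondecreasing, tends to $0$ at $0$, is constant on $[\eps,1)$, and has integral $1/n$. Suppose that deterministic monotone rules $x^m$, with values in $X^\le$, have reduced forms $q^m\to q$. By monotonicity and the continuity of $q$, the convergence is also pointwise.

\paragraph{Step 1: A finite grid.} For each $i$, independently draw a set $H_i$ of $h$ uniform points from $(\eps,1)$ and a set $L_i$ of $l$ uniform points from $(0,\eps)$. Let $H=\prod_iH_i$ and $\Lambda=\prod_i(H_i\cup L_i)$. For $x=x^m$ and $r\in H_{-i}$, define the threshold
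\[
\tau_i(r)=\min\{t\in H_i\cup L_i:x_i(t,r)=1\}\,,
\]
with $\min\emptyset=\infty$. We claim that, for suitable $h$, $l$, and $m$, the following hold together with positive probability.
\begin{compactenum}[(a)]
\item The object is allocated at every point of $\Lambda$.
\item On $\Lambda$, changing $s_i$ within $H_i$ never changes $x_i$.
\item Every agent wins somewhere in $H$.
\item If $r,r'\in H_{-i}$ differ in every coordinate and $\tau_i(r)<\infty$, then $\tau_i(r')\ne\tau_i(r)$.
\end{compactenum}

Each grid point has a bounded density. The set where $x^m$ withholds the object has measure $1-\sum_i\int q_i^m\to0$. For $t,t'>\eps$, monotonicity gives
\[
\int|x_i^m(t,s_{-i})-x_i^m(t',s_{-i})|\dd s_{-i}=|q_i^m(t)-q_i^m(t')|\to0\,.
\]
So for fixed $h$ and $l$, the probability of (a) and (b) tends to one as $m\to\infty$.

Agent $i$ wins on a subset of $(\eps,1)^n$ of measure at least $\int q_i^m-n\eps$, which tends to $1/n-n\eps\ge1/20$. The grid $H$ contains $h$ independent points. The upper limit of the probability that (c) fails is thus at most $n(19/20)^h$. Fix $h$ so that this is below $1/3$.

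Given $H_i\cup L_i$, let $\delta_i^m$ be the largest increment of $q_i^m$ along these ordered points, starting from the value $0$. For a uniform $r\in(0,1)^{n-1}$ and a sample point $t$, we have $\Pr(\tau_i(r)\le t)=q_i^m(t)$. Two points of $H_{-i}$ that differ in every coordinate are independent, with densities below $2$. They therefore share a finite threshold with conditional probability at most $2\delta_i^m$. The properties of $q_i$ give $\lim_{l\to\infty}\lim_{m\to\infty}\E[\delta_i^m]=0$. The number of pairs does not depend on $l$. Taking $l$ large and then $m$ large proves the claim.

\paragraph{Step 2: Two or three agents.} Fix a rule and a grid satisfying (a)--(d). By (b), an agent who wins at a point of $H$ wins on the whole line of $H$ through it in her own direction. If $n=2$, the two agents' lines meet, a contradiction.

If $n=3$, let the agents win on the lines $(\cdot,a_2,a_3)$, $(b_1,\cdot,b_3)$, and $(c_1,c_2,\cdot)$, respectively. Consider $s^*=(b_1,c_2,a_3)$. The lines through $s^*$ in directions $1$, $2$, and $3$ contain points won by agents $3$, $1$, and $2$, respectively. So none of the three agents wins at $s^*$, contradicting (a).

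\paragraph{Step 3: Four agents.} For $t\in H_i\cup L_i$ and $r\in H_{-i}$, (a) gives
\[
\ind\{\tau_i(r)\le t\}=1-\sum_{j\ne i}x_j(t,r)\,.
\]
By (b), the $j$th term does not depend on $r_j$. So the alternating sum of this function over the eight corners of any box in $H_{-i}$ is zero. Taking differences, the same holds for $\ind\{\tau_i(r)=t\}$.

Let $i$ win at $(s_i,r)\in H$, and put $t=\tau_i(r)$. Suppose that for each $j\ne i$, replacing $r_j$ by some $r_j'\in H_j$ changes the threshold. In the box spanned by $r$ and $r'$, the corners with sign opposite to that of $r$ are its three neighbors and $r'$. None has threshold $t$, by the supposition and (d). The alternating sum is then nonzero, a contradiction. Hence, for some $j\ne i$, agent $i$ wins on the entire plane of $H$ through $(s_i,r)$ with directions $\{i,j\}$.

Form a graph on the four agents whose edges are the pairs $\{i,j\}$ that arise in this way. By (c), it has no isolated vertex. It has no two disjoint edges, since planes with complementary directions intersect and would have different winners. So it is a star, say with center $4$.

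Every point of $H$ now lies on a line in direction $4$ with a constant winner, so the winner does not depend on $s_4$. Fix $s_4$. Agents 1, 2, and 3 all win in this slice, so the point $s^*$ of Step 2 exists and must be won by agent 4. She then wins on an entire line through $s^*$ in one of the directions $1$, $2$, and $3$. But each of these lines contains a point won by another agent, a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:rivals}}

The next lemma selects a small jury in a way that non-jurors cannot affect. It adapts the random-pointer construction of \citet{bsw}, with the starting row read from the input itself.

\begin{lemma}\label{lem:jury}
There is an integer $m=O(k^2\log(k+1))$, $m\ge2$, with the following property. Every product $\prod_{i=1}^mI_i$ of bounded intervals of positive length has a finite partition into boxes $\Gamma=\prod_i\Gamma_i$ of positive volume, each with a nonempty jury $J(\Gamma)\subseteq\{1,\dots,m\}$, such that $\Gamma_i=I_i$ for $i\notin J(\Gamma)$. At a uniform point, each agent is a juror with probability at most $1/(2k)$.
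\end{lemma}

\begin{proof}
Let $w=4k$, and let $\rho\ge2$ be the least integer with $\rho\ge12k\ln\rho$. Arrange $m=\rho w$ agents in rows of size $w$, indexed modulo $\rho$. Cut each $I_i$ into $\rho w$ equal intervals. The interval containing an agent's type encodes a pointer to an agent in the next row and, independently, a label modulo $\rho$.

The pointer graph has at least one cycle. Let the \emph{starting row} be the sum of the labels of all agents on cycles. Let the jury consist of that row and all agents reachable from it.

Every cycle passes through the starting row and so lies in the jury. This remains true if the non-jurors' types are changed. Such a change therefore preserves the cycles, the starting row, and the jury. Fixing the jurors' intervals thus defines a partition into boxes of the required form.

The starting row is uniform and independent of the pointers. Let $Y_t$ be the number of agents reached from it in exactly $t$ steps, for $0\le t<\rho$. These agents make up the jury. For $t<\rho-1$, the Bonferroni inequality and $Y_t\le w$ give
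\[
\E[Y_{t+1}\mid Y_t]=w\big(1-(1-1/w)^{Y_t}\big)\le Y_t-\frac{Y_t(Y_t-1)}{3w}\,.
\]
By Jensen's inequality, $y_t=\E[Y_t]-1$ satisfies $y_{t+1}\le y_t-y_t^2/(3w)$. Induction gives $y_t\le3w/(t+3)$. By symmetry, each agent is a juror with probability
\[
\frac1{\rho w}\sum_{t=0}^{\rho-1}(1+y_t)\le\frac1w+\frac{3\ln\rho}\rho\le\frac1{2k}\,.\qedhere
\]
\end{proof}

Let $n_0(k)=2(m+k)$. Choose disjoint sets $A$ and $B$ of $m+k$ rivals each. Apply Proposition~\ref{prop:level} to the groups $A$, $B$, and, if it is nonempty, the set of remaining agents. A rival is \emph{served} if her allocation is positive. By (i) and the exchange property, $x^\omega$ serves a member of $A$ or $B$ only if she is among the first $k$ of her group under $\succ_\omega$.

We construct a Borel map $s\mapsto(\omega,\tilde s)$ and set $x(s)=x^\omega(\tilde s)$. The map will have two properties.
\begin{compactenum}[(I)]
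\item It carries Lebesgue measure to $P\otimes\mathrm{Leb}$.
\item If $i\notin A\cup B$ or $x_i(s)>0$, then $\tilde s_i=s_i$, and raising $s_i$ changes $(\omega,\tilde s)$ only by raising $\tilde s_i$ to the same value.
\end{compactenum}
Property (II) makes $x$ monotone, since each $x^\omega$ is monotone and rivals' allocations are nonnegative. For every bounded Borel $h$, (II) and then (I) give
\[
\int h(s_i)x_i(s)\dd s=\int h(\tilde s_i)x_i^\omega(\tilde s)\dd s=\int_0^1h(t)q_i(t)\dd t\,.
\]
So $x$ has reduced form $q$, as required.

Let $\alpha$ be the $(k+1)$st highest level in $A$, counted with multiplicity. Let $D_A$ be the set of members of $A$ with level below $\alpha$. Define $\beta$ and $D_B$ likewise for $B$. We use the following observation, and its analogue for $B$.
\begin{quote}
$(*)$ If $i$ is among the first $k$ of $A$ under some $\succ_\omega$, then $i\notin D_A$, and raising her type changes neither $\alpha$ nor $D_A$.
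\end{quote}
Indeed, by (ii), fewer than $k$ members have a strictly higher level than $i$. So her level is at least $\alpha$. After she raises it, at most $k$ levels exceed $\alpha$, and the same agents as before have level at least $\alpha$.

We split the profiles into four cases. The set $\Sigma$ of profiles in each case is mapped so that Lebesgue measure on $\Sigma$ is carried to $P\otimes\mathrm{Leb}|_\Sigma$. This gives (I). Types are unchanged unless stated otherwise. The types of agents outside $A\cup B$ are never changed or consulted, so (II) holds for them.

\paragraph{Case 1: $D_A\ne\emptyset$.} Let $j=\min D_A$, and write $\{t:\ell_j(t)<\alpha\}=(0,\lambda)$. Moving $s_j$ within this interval changes neither $\alpha$ nor $D_A$. Use a fixed Borel map of $s_j/\lambda$ to generate $\omega\sim P$ and an independent uniform $t\in(0,1)$, and set $\tilde s_j=\lambda t$. This has the required law. Applying $(*)$ at $\tilde s$ shows that $j$ is not served and that (II) holds for $A$. It holds for $B$ because $s_B$ is not consulted.

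\paragraph{Case 2: $D_A=\emptyset$ and $D_B\ne\emptyset$.} Do the same with $B$. By $(*)$, a served member of $A$ who raises her type stays in this case, so (II) holds.

\paragraph{Case 3: $D_A=D_B=\emptyset$, and $\alpha$ or $\beta$ is not an atom of its group.} At least $m\ge2$ members of a group then share a level that is not an atom. These profiles form a null set. Use a fixed $\omega_0$ and $\tilde s=s$. Property (II) follows from $(*)$.

\paragraph{Case 4: $D_A=D_B=\emptyset$, and $\alpha$ and $\beta$ are atoms.} Treat each of the countably many pairs $(\alpha,\beta)$ separately. By (iii), $\phi_A^\omega(\alpha)\ne\phi_B^\omega(\beta)$ for every $\omega$. Exchanging $A$ and $B$ if necessary, assume that
\[
\Omega_1=\{\omega:\phi_A^\omega(\alpha)>\phi_B^\omega(\beta)\}\quad\text{has probability }p\le1/2\,.
\]
We make $(\omega,\tilde s_A)$ a function of $s_A$ alone, so (II) holds for $B$ by $(*)$. Here $s_A$ ranges over
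\[
K=\{s_A:\text{all levels are at least }\alpha,\text{ and at most }k\text{ exceed }\alpha\}\,.
\]
Let $I_i=\ell_i^{-1}(\alpha)$, and write $I_J=\prod_{j\in J}I_j$. We may assume $K\ne\emptyset$. By (iv), at least $m$ of the intervals $I_i$, $i\in A$, have positive length. Apply Lemma~\ref{lem:jury} to $m$ of them. For a set $T\subseteq A$ of $k$ agents, let $e(T)$ be the probability that the jury is disjoint from $T$. Then $e(T)\ge1/2\ge p$.

\emph{Simulating $\Omega_1$.} For a box $\Gamma$ with jury $J$, let
\[
\hat\Gamma=\{s_A\in K:s_j\in\Gamma_j\text{ for all }j\in J\}\,.
\]
These sets are disjoint, because two disjoint boxes are separated in a coordinate that belongs to both juries.

If $p=0$, accept no profile. Otherwise, on $\hat\Gamma$, use a Borel map of $s_J\in\Gamma_J$ to generate three independent variables: $\omega\sim P(\cdot\mid\Omega_1)$, a uniform $\tilde s_J\in I_J$, and a uniform $u\in(0,1)$. Leave the other types unchanged. Let $T$ be the first $k$ members of $A$ at $\tilde s_A$ under $\succ_\omega$. \emph{Accept} the profile, and adopt this $(\omega,\tilde s_A)$, if
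\[
T\cap J=\emptyset\quad\text{and}\quad u\le p/e(T)\,.
\]
This map preserves every agent's level.

Fix $(\omega,\tilde s_A)\in\Omega_1\times K$, with its set $T$. Every agent above level $\alpha$ belongs to $T$, so $T\cap J=\emptyset$ implies $\tilde s_J\in I_J$. At this point, the image of Lebesgue measure on the accepted profiles therefore has density
\[
\sum_{\Gamma:\,J(\Gamma)\cap T=\emptyset}\frac{|\Gamma_{J(\Gamma)}|}{|I_{J(\Gamma)}|}\cdot\frac1p\cdot\frac p{e(T)}=1
\]
with respect to $P\otimes\mathrm{Leb}$. The accepted profiles thus account exactly for $\Omega_1\times K$.

A served member of $A$ belongs to $T$ and so is not a juror. If she raises her type, the profile stays in $K$ by $(*)$. The box, $\omega$, $\tilde s_J$, $u$, and $T$ do not change. So (II) holds at accepted profiles.

\emph{Simulating $\Omega\setminus\Omega_1$.} For $H\subseteq A$ with $\#H\le k$, let
\[
K_H=\prod_{i\in H}\{\ell_i>\alpha\}\times I_{A\setminus H}\,.
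\]
These sets partition $K$, and each nonempty one has positive measure. Within $K_H$, acceptance does not depend on $s_H$. Indeed, members of $H$ are not jurors, and $T$ consists of $H$ and the first $k-\#H$ of the other members. Since levels are preserved, the accepted part of $K_H$ has measure $p|K_H|$. The rest is therefore of the form
\[
\prod_{i\in H}\{\ell_i>\alpha\}\times Z_H\,,\qquad\text{with }|Z_H|=(1-p)|I_{A\setminus H}|\,.
\]

On this set, keep $\tilde s_H=s_H$. Obtain $(\omega,\tilde s_{A\setminus H})$ from a Borel map $Z_H\to(\Omega\setminus\Omega_1)\times I_{A\setminus H}$ that carries Lebesgue measure to $P\otimes\mathrm{Leb}$. These profiles account exactly for $(\Omega\setminus\Omega_1)\times K$, which completes (I).

For $\omega\notin\Omega_1$, all $m+k$ members of $B$ outrank every member of $A$ at level $\alpha$, by (ii). By (i) and the exchange property, the only members of $A$ who can be served are those in $H$. Raising one of their types changes nothing else in $(\omega,\tilde s)$. This completes (II). \qed

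\end{document}
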